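\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\tc}{\tilde\chi}
\newcommand{\ve}{\varepsilon}
\newcommand{\bw}{\mathbf w}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Quasilinear Schr\"odinger equations]{Quasilinear Schr\"odinger equations with large data: the sharp regularity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that quasilinear Schr\"odinger equations with quadratic interactions are locally well-posed for large nontrapping data in $l^1H^s(\R^d)$ if $s>\frac d2+2$, and if $s>\frac d2+1$ when the metric does not depend on the gradient. This is one derivative below the theorem of Marzuola, Metcalfe and Tataru, and uniqueness is unconditional. The second range is optimal in every dimension and the first is optimal for $d\ge2$: norm inflation occurs at the endpoint and below.
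\end{abstract}

\maketitle

\section{History and Statement of the Results}

This paper concerns the Cauchy problem for the equations
\begin{align}
iu_t+g^{jk}(u,\nabla u)\p_j\p_ku&=F(u,\nabla u),\label{eq1}\\
iu_t+\p_jg^{jk}(u)\p_ku&=F(u,\nabla u),\label{eq2}
\end{align}
where $u:[0,T]\times\R^d\to\mathbb C^m$. The functions $g$ and $F$ are smooth in the real sense, so they may involve complex conjugates. The matrix $g$ is real, symmetric and uniformly positive definite, and
\[
g(0)=I_d,\qquad F(0)=0,\qquad DF(0)=0.
\]
If $u$ solves \eqref{eq1}, then $(u,\nabla u)$ solves a system of type \eqref{eq2}.

Kenig, Ponce and Vega \cite{KPV} constructed local solutions for very regular, localized, nontrapping data; see \cite{KPRV} for indefinite metrics. Some decay is needed because of the condition of Mizohata \cite{Miz} and Ichinose \cite{Ich} on the integrals of the first order coefficients along bicharacteristics. Marzuola, Metcalfe and Tataru measured this decay by the norm
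\[
\|u\|_{l^1H^s}^2=\sum_\lambda\lambda^{2s}\|u_\lambda\|_{l^1_\lambda}^2,\qquad
\|f\|_{l^1_\lambda}=\sum_{Q\in\cQ_\lambda}\|f\|_{L^2(Q)}.
\]
Here $\lambda\ge1$ is dyadic, $u_\lambda$ is a Littlewood--Paley piece, and $\cQ_\lambda$ is a tiling of $\R^d$ by cubes of side $\lambda$. They proved well-posedness of \eqref{eq1} for $s>\frac d2+3$ and of \eqref{eq2} for $s>\frac d2+2$, for small data in \cite{MMT1} and for nontrapping data in \cite{MMT3}. Pineau and Taylor \cite{PT} studied indefinite metrics in the same range. To our knowledge these exponents have not been lowered, even for small data.

As noted in \cite{MMT1}, the exponent for \eqref{eq2} lies one derivative above the semilinear threshold $\frac d2+1$ of Bejenaru and Tataru \cite{Bej,BT}, whose sharpness is credited there to Schottdorf \cite{Sch}. For cubic interactions and small data in $H^s$, one derivative was gained over \cite{MMT2} by Ifrim and Tataru \cite{IT1,IT2} and by Ifrim, Pineau and Tataru \cite{IPT}.

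Here we remove the gap for the quadratic problem with large data. Our metrics are $C^1$ but need not be $C^{1,1}$, so bicharacteristics may branch. The nontrapping condition is imposed on all of them.

\begin{defn}
A $C^1$ metric $g$ is nontrapping if every solution of Hamilton's equations for $a=g^{jk}(x)\xi_j\xi_k$ with $\xi\ne0$ satisfies $|x(t)|\to\infty$ as $t\to\pm\infty$. A datum is nontrapping if its metric is.
\end{defn}

\begin{thm}\label{t:main}
Let $d\ge1$.

a) Let $s>\frac d2+2$ and let $u_0\in l^1H^s$ be nontrapping. There are $T>0$ and a neighborhood $\mathcal O$ of $u_0$ in $l^1H^s$ such that for each datum in $\mathcal O$ the equation \eqref{eq1} has exactly one solution in $C([0,T];l^1H^s)$. The solution remains nontrapping and depends continuously on the datum. If the datum belongs to $l^1H^\sigma$ with $\sigma>s$, the solution belongs to $C([0,T];l^1H^\sigma)$.

b) These conclusions hold for \eqref{eq2} when $s>\frac d2+1$.
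\end{thm}

Uniqueness is asserted without any auxiliary space-time norm. The next theorem shows that the ranges cannot be enlarged.

\begin{thm}\label{t:ill}
a) Let $d\ge2$ and $s\le\frac d2+2$. There is a system \eqref{eq1} with the following property. For each $\ve>0$ there is a nontrapping Schwartz datum of $l^1H^s$ norm less than $\ve$ whose smooth solution has $\|u(t)\|_{H^s}>\ve^{-1}$ at some time $t<\ve$.

b) For $d\ge1$ and $s\le\frac d2+1$ there is a system \eqref{eq2} with this property.
\end{thm}

\begin{rem}
We do not know whether the range for \eqref{eq1} is optimal when $d=1$. We do not treat indefinite metrics, or the cubic problem in $H^s$.
\end{rem}

From the earlier theory we use only the existence of regular solutions.

\begin{thm}[\cite{MMT3}]\label{t:MMT}
Let $\sigma>\frac d2+3$. For each nontrapping datum in $l^1H^\sigma$, each of \eqref{eq1}, \eqref{eq2} has a solution in $C([0,T];l^1H^\sigma)$ for some $T>0$.
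\end{thm}

Several ideas in the proof have known sources. Bilinear bounds from interaction Morawetz identities go back to Planchon and Vega \cite{PV}. We follow \cite{IT1,IT2} and especially \cite{IPT} in using them for quasilinear flows. The positive commutator with an escape function is due to Doi \cite{Doi}, and the removal of $\nabla\bar u$ to Chihara \cite{Ch}; both are used in \cite{MMT3}. Smooth Lyapunov functions for continuous vector fields are studied in \cite{FS,BS}. The telescoping of nonlinear functions is Meyer's \cite{Mey}, and time intervals depending on the frequency appear in \cite{KT}.

Section \ref{s:not} fixes the notation and Section \ref{s:out} outlines the argument. The bilinear and nonlinear estimates are in Section \ref{s:bil}, the escape function is built in Section \ref{s:trap}, and the main linear estimate is proved in Section \ref{s:lin}. The last two sections prove the two theorems.

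\section{Function Spaces and Notations}\label{s:not}

Through Section \ref{s:proof} we consider \eqref{eq2} and fix a nontrapping $u_0\in l^1H^{s_0}$. We put
\[
s_0=\tfrac d2+1+\delta,\quad 0<\delta<\tfrac14,\qquad r=s_0-1,\quad\delta_1=\delta/10,\quad D=2d+2,
\]
and fix $\sigma_*>s_0$. Implicit constants may depend on these parameters and on $g,F,u_0$. Time intervals lie in $[0,T]$, with $T\le1$. We write $A_h=\p_jh^{jk}\p_k$, $U=(u,\nabla u)$, $Z=(z,\nabla z)$ and $\Phi=(\phi,\nabla\phi)$.

\subsection{Localizations}
The multiplier $S_{\le\lambda}$ is radial, equals $1$ for $|\xi|\le\lambda$ and vanishes for $|\xi|\ge2\lambda$. We set $u_{\le\lambda}=S_{\le\lambda}u$ and $u_\lambda=u_{\le\lambda}-u_{\le\lambda/2}$, with $u_{\le1/2}=0$. The notation $\mu\sim\lambda$ means $\lambda/8\le\mu\le8\lambda$.

A small constant $\delta_0$, depending on $u_0$, will be fixed in Section \ref{ss:bil}. For $\lambda\ge2$ we split $u_\lambda=\sum_{\omega\in\Omega_\lambda}u_\omega$, where $u_\omega=P_\omega u$. The symbol $p_\omega\ge0$ is supported in $B(\xi_\omega,\delta_0\lambda)$, with $\lambda/2\le|\xi_\omega|\le2\lambda$. These finite families are rescalings of one another and are symmetric under $\xi\to-\xi$. The set $\Omega_1$ has one element, with $P_\omega=S_{\le1}$ and $\xi_\omega=0$.

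We call $\omega\in\Omega_\lambda$ and $\omega'\in\Omega_\mu$ \emph{transversal} if
\[
|\xi_\omega-\xi_{\omega'}|\ge\max(\lambda,\mu)/100.
\]
This always holds when $\mu\le\lambda/8$.

Let $\chi$ be a real Schwartz function with $\chi\ge1$ on the unit cube and with $\hat\chi$ supported in $B(0,\delta_0)$. For $Q\in\cQ_\lambda$ with center $x_Q$ put
\[
\chi_Q=\chi((x-x_Q)/\lambda),\qquad\tc_Q=\la(x-x_Q)/\lambda\ra^{-D},\qquad v_{\omega,Q}=\chi_Qv_\omega.
\]
Then $\sum_{\omega,Q}\|v_{\omega,Q}\|_{L^2}\approx\|v_\lambda\|_{l^1_\lambda}$.

We use two maximal functions at frequency $\lambda$:
\[
f^*(x)=\sup_y\la\lambda y\ra^{-D}|f(x-y)|,\qquad M_\lambda f(x)=\sup_y\la\lambda y\ra^{-2D}|f(x-y)|.
\]
Operators with Schwartz kernels at scale $\lambda^{-1}$ are bounded pointwise by $M_\lambda$. If $f$ has frequency $\lesssim\lambda$, then $|\nabla^kf|\lesssim\lambda^kM_\lambda f$ and $(f^*)^2\lesssim\varphi_\lambda*|f|^2$, where $\varphi_\lambda=\lambda^d\la\lambda x\ra^{-2D}$. Set $v^\sharp_\omega=M_\lambda v_\omega$ and $v^\sharp_\lambda=\sum_{\omega\in\Omega_\lambda}v^\sharp_\omega$. The definitions give
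\begin{equation}\label{sharp}
v_\omega^\sharp\lesssim\sum_{Q\in\cQ_\lambda}\tc_Q\,v^*_{\omega,Q}.
\end{equation}

\subsection{Waves and test functions}
Fix a large $C_0$ depending on $u_0$. A \emph{wave} of type $\omega\in\Omega_\lambda$ on $I$ is a function $v\in C^1(I;\mathcal S)$ together with a real symmetric matrix $h(t,x)$, subject to two conditions. First, $\hat v$ is supported in $B(\xi_\omega,2\delta_0\lambda)$, or in $B(0,3)$ if $\lambda=1$. Second, $|h-g(u_0)|\le\delta_0$, $|\nabla h|\le C_0$, and the function
\[
[h]=|\nabla h|+\lambda^{-1}|\nabla^2h|+\lambda^{-2}|\nabla^3h|+\lambda^{-1}|\p_th|
\]
is bounded. With all norms taken over $I\times\R^d$, define
\begin{align*}
N_0(v)^2&=\|v\|_{L^\infty L^2}^2+\iint v^*\big(\lambda[h]v^*+|(i\p_t+A_h)v|\big),\\
N(v)&=N_0(v)+\lambda^{-\frac{d-1}4-\delta_1}\|v\|_{L^4}.
\end{align*}
These quantities are monotone and subadditive in $I$.

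A \emph{test function} of type $\omega\in\Omega_\lambda$ on $I$ is a function $w\ge0$ such that $w(t,x+y)\le(4\la\lambda y\ra)^Dw(t,x)$ and
\begin{gather}
\|w\|_{L^\infty L^2}\le1,\qquad\|w\|_{L^4}\le\lambda^{\frac{d-1}4+\delta_1},\qquad\|w\|_{L^2(I\times Q)}\le(\varrho/\lambda)^{\frac12},\label{T1}\\
\|z^*w\|_{L^2}\le\min(\lambda,\mu)^{\frac{d-1}2}\max(\lambda,\mu)^{-\frac12}N(z).\label{T2}
\end{gather}
Here $Q$ is any cube of side $\varrho\ge1$, and $z$ is any wave on $I$ whose type $\omega'\in\Omega_\mu$ is transversal to $\omega$. Source terms are measured by
\[
\|f\|_{Y_\omega}=\sup_w\iint|f|\,w,
\]
where $w$ ranges over the test functions.

\section{Outline of the Proof}\label{s:out}

{\bf 1. The paradifferential equation.} Write \eqref{eq2} as $iu_t+\mathcal N(u)=0$. The linearization of $\mathcal N$ at $z$ is
\[
\cL(z)v=A_{g(z)}v+\p_j(b_1^j(Z)v)+b_2^j(Z)\p_jv+b_3(Z)v.
\]
The $b_i$ are smooth, take values in real-linear maps, and vanish at $Z=0$. Let $u,\tilde u\in C([0,T];l^1H^{s_0})$ be solutions, with any data, such that
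\begin{equation}\label{close}
\|u(t)-u_0\|_{l^1H^{s_0}}\le\eta,\qquad\|\tilde u(t)-u_0\|_{l^1H^{s_0}}\le\eta,\qquad0\le t\le T.
\end{equation}
Put $z^\tau=\tau u+(1-\tau)\tilde u$. We treat two cases together:
\begin{itemize}
\item[(A)] $\tilde u=u$, \ $v=u$, \ $z^{\mu,\tau}=u_{\le\mu/2}+\tau u_\mu$;
\item[(B)] $v=u-\tilde u$, \ $z^{\mu,\tau}=z^\tau$.
\end{itemize}
In both cases the fundamental theorem of calculus gives
\[
iv_t+\sum_\mu\int_0^1\cL(z^{\mu,\tau})v_\mu\,d\tau=0.
\]
Let $\ell=\max(\lambda/64,\ell_0)$ and define
\[
\cL_\lambda=\int_0^1\cL(z^\tau_{\le\ell})\,d\tau,\qquad h_\lambda=\int_0^1g(z^\tau_{\le\ell})\,d\tau,\qquad W_\lambda=M_\lambda U_{\le\ell}+M_\lambda\tilde U_{\le\ell}.
\]
The dyadic number $\ell_0$ is fixed so large, and $\eta$ is so small, that $|h_\lambda-g(u_0)|\le\delta_0$. Put $\tilde v_\lambda=\sum_{\mu\sim\lambda}v_\mu$ and $\tilde v_\lambda^\sharp=\sum_{\mu\sim\lambda}v_\mu^\sharp$. For $\omega\in\Omega_\lambda$ we obtain
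\begin{gather}
i\p_tv_\omega+P_\omega\cL_\lambda\tilde v_\lambda=e_\omega,\label{para}\\
e_\omega=-\sum_{\mu\not\sim\lambda}P_\omega\int_0^1\cL(z^{\mu,\tau})v_\mu\,d\tau-\sum_{\mu\sim\lambda}P_\omega\int_0^1\big(\cL(z^{\mu,\tau})-\cL(z^\tau_{\le\ell})\big)v_\mu\,d\tau.\notag
\end{gather}

\medskip
{\bf 2. The norms.} We regard $v_{\omega,Q}$ as a wave with metric $h_\lambda$, and set
\[
n_\lambda(v;I)=\sum_{\omega\in\Omega_\lambda}\sum_{Q\in\cQ_\lambda}N(v_{\omega,Q}).
\]
The quantities $n_\lambda(u;I)$ and $n_\lambda(\tilde u;I)$ always refer to case (A).

An \emph{envelope} is a positive sequence with $\gamma_\mu\le\gamma_\lambda\max(\mu/\lambda,\lambda/\mu)^{\delta_1}$. Given $1\le\kappa\le\infty$, an interval is \emph{$\lambda$-admissible} if its length is at most $\kappa/\lambda$. We use the parameters
\begin{itemize}
\item[(A)] $c_\lambda=\lambda^{-\sigma}\gamma_\lambda$, with $s_0\le\sigma\le\sigma_*$, any envelope $\gamma$ and any $\kappa$;
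\item[(B)] $c_\lambda=\lambda^{-d/2}$ and $\kappa=\infty$.
\end{itemize}
The bootstrap hypothesis on the coefficients is
\begin{equation}\label{H}
n_\nu(u;J),\ n_\nu(\tilde u;J)\le B\nu^{-s_0}\quad\text{for all $\nu$ and all $\nu$-admissible $J$.}
\end{equation}

\medskip
{\bf 3. The main estimate.} Theorem \ref{t:main} will follow from the next proposition.

\begin{prop}\label{p:main}
There are $\eta,T_0>0$ such that for $T\le T_0$ the solutions satisfying \eqref{close} have the following properties.

a) Let $s_0\le\sigma\le\sigma_*$ and $u\in L^\infty l^1H^\sigma$. If $\|u_\lambda(0)\|_{l^1_\lambda}\le\lambda^{-\sigma}\gamma_\lambda$ for an envelope $\gamma$, then $\|u_\lambda(t)\|_{l^1_\lambda}\lesssim\lambda^{-\sigma}\gamma_\lambda$ on $[0,T]$.

b) We have $\sup_{t,\lambda}\lambda^{d/2}\|(u-\tilde u)_\lambda(t)\|_{l^1_\lambda}\lesssim\sup_\lambda\lambda^{d/2}\|(u-\tilde u)_\lambda(0)\|_{l^1_\lambda}$.
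\end{prop}

\medskip
{\bf 4. The gain of one derivative.} The basic term is $\lambda\iint|U_\nu||v_\lambda|^2$ with $\nu\ll\lambda$. Placing $U_\nu$ in $L^\infty$ on cubes of side $\nu$ costs $\nu^{d/2+1}$. Using \eqref{T2} instead costs $\nu^{d/2}$. Balanced interactions either contain a transversal pair or are at least cubic. In the latter case an $L^4$ bound suffices.

\medskip
{\bf 5. Large data.} We compare $u$ with a fixed $\phi\in C_c^\infty$. The contribution of $\phi$ is controlled by an escape function, and that of $u-\phi$ is small. To avoid a circular choice of constants, the bounds on the escape function that enter the leading terms must be independent of $\phi$.

\medskip
{\bf 6. The bootstrap.} For $\kappa=1$, the hypothesis \eqref{H} holds for every solution satisfying \eqref{close}. We then double $\kappa$ repeatedly. No extra regularity is used, and this is why uniqueness is unconditional.

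\section{Bilinear and nonlinear estimates}\label{s:bil}

\subsection{Local energy and bilinear bounds}\label{ss:bil}

\begin{prop}\label{p:bil}
Let $\delta_0$ be small and let $v$ be a wave of type $\omega\in\Omega_\lambda$.

a) The function $v^*/(CN(v))$ is a test function of type $\omega$.

b) If $d\ge2$, then $\|v\|_{L^4}\lesssim\lambda^{\frac{d-1}4}N_0(v)$.

c) Let $d=1$, and let $\Psi(t,x)$ be a $C^1$ function with $|\Psi-x|+|\Psi_x-1|\le\delta_0$ and $|\Psi_t|\lesssim1$. Then $v^*(t,\Psi(t,x))/(CN(v))$ is a test function of type $\omega$.
\end{prop}

\begin{proof}
We may assume that all waves are scalar. For bounded frequencies, Bernstein's inequality gives all the estimates.

Let $G$ be a real symmetric matrix of any signature, and let $(i\p_t+A_G)\bw=\mathbf f$. For a real function $\Gamma(x)$ put $X=G\nabla\Gamma$. Integration by parts gives
\begin{equation}\label{vir}
\frac d{dt}\int X\cdot\Im(\bar\bw\nabla\bw)=2\int\nabla^2\Gamma(G\nabla\bw,G\nabla\bar\bw)-\frac12\int(A_G^2\Gamma)|\bw|^2+\int\mathrm{Err},
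\end{equation}
where
\begin{multline*}
\mathrm{Err}=\big(2G^{ij}\p_iG^{kl}\p_l\Gamma-X\cdot\nabla G^{jk}\big)\Re(\p_j\bw\,\p_k\bar\bw)\\
+X_t\cdot\Im(\bar\bw\nabla\bw)+2\Re\big(\mathbf f\,(X\cdot\nabla+\tfrac12\operatorname{div}X)\bar\bw\big).
\end{multline*}

\emph{Local energy.} Take $\bw=v$, $G=h$ and $\Gamma=(\varrho^2+|x-x_0|^2)^{1/2}$ with $\varrho\ge1$. Then $\nabla^2\Gamma\ge\varrho^2\Gamma^{-3}$ and $|A_h^2\Gamma|\lesssim1+\lambda^2[h]$. After integration in time, all terms but the first one on the right of \eqref{vir} are $O(\lambda N_0(v)^2)$. Thus
\[
\varrho^{-1}\iint\la(x-x_0)/\varrho\ra^{-3}|\nabla v|^2\lesssim\lambda N_0(v)^2.
\]
For $\lambda\ge2$ we have $(v^*)^2\lesssim\lambda^{-2}\varphi_\lambda*|\nabla v|^2$, which gives the last bound in \eqref{T1}. The other two bounds there are immediate.

\emph{Two waves.} Let $(z,h_1)$ and $(v,h_2)$ be waves of frequencies $\mu\le\lambda$, and let $\mathfrak e=\|h_1-h_2\|_{L^\infty}\le2\delta_0$. We apply \eqref{vir} in $\R^{2d}$ with
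\[
\bw=z(x)\bar v(y),\qquad G=\operatorname{diag}(h_1(x),-h_2(y)),\qquad\Gamma=(\mu^{-2}+|x-y|^2)^{1/2}.
\]
In this step the constants do not depend on $\delta_0$. Put $\mathcal P=N_0(z)^2N_0(v)^2$. Because $G$ is block diagonal, the boundary terms and the integral of $\mathrm{Err}$ are $O(\lambda\mathcal P)$.

We have $|\nabla^k\Gamma|\lesssim\Gamma^{1-k}$ and $|h_1(x)-h_2(y)|\lesssim\mathfrak e+\Gamma$. The only term of $A_G^2\Gamma$ with no derivative on the metrics is a contraction of $(h_1(x)-h_2(y))^{\otimes2}$ with $\nabla^4\Gamma$. Hence
\[
|A_G^2\Gamma|\lesssim\mathfrak e^2\Gamma^{-3}+\mu+\mu^2[h_1](x)+\lambda^2[h_2](y).
\]
The first integrand on the right of \eqref{vir} is at least
\[
\mu^{-2}\Gamma^{-3}|h_1\nabla_x\bw+h_2\nabla_y\bw|^2\ge\mu^{-2}\Gamma^{-3}\big(c|(\nabla_x+\nabla_y)\bw|^2-C(\mathfrak e+\Gamma)^2|\nabla_x\bw|^2\big).
\]
Using the weighted Bernstein inequality in $x$, we conclude that
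\begin{equation}\label{mor}
\mu\iiint\frac{|(\nabla_x+\nabla_y)\bw|^2}{\la\mu(x-y)\ra^3}\lesssim\lambda\mathcal P+\mathfrak e^2\mu^3\iiint\frac{|\bw|^2}{\la\mu(x-y)\ra^3}.
\end{equation}

Suppose that the types are transversal. For fixed $x-y$, the function $\bw$ has frequency $\gtrsim\lambda$ in the remaining variable. By Plancherel's theorem the left side of \eqref{mor} controls $\mu\lambda^2\iiint\la\mu(x-y)\ra^{-3}|\bw|^2$, and it absorbs the last term when $\delta_0$ is small. Therefore
\[
\|z^*v^*\|_{L^2}^2\lesssim\mu^d\iiint\la\mu(x-y)\ra^{-3}|\bw|^2\lesssim\mu^{d-1}\lambda^{-1}\mathcal P.
\]
This proves (a).

For (b) take $z=v$, so that $\mathfrak e=0$. Bernstein's inequality in $x-y$ turns \eqref{mor} into $\|\nabla|v|^2\|_{L^2}^2\lesssim\lambda^dN_0(v)^4$. Apply Nash's inequality
\[
\|f\|_{L^2}^2\lesssim\|f\|_{L^1}^{\frac4{d+2}}\|\nabla f\|_{L^2}^{\frac{2d}{d+2}}
\]
to $f=|v|^2$ and integrate in time. This gives $\|v\|_{L^4}^4\lesssim\lambda^{d^2/(d+2)}N_0(v)^4$, and $d^2/(d+2)\le d-1$ for $d\ge2$.

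\emph{Proof of (c).} Only \eqref{T2} needs an argument. Put
\[
\rho_v=\varphi_{\delta_0\lambda}*|v|^2,\qquad j_v=\varphi_{\delta_0\lambda}*(2h\Im\bar vv_x).
\]
Then $(v^*)^2\lesssim\rho_v$ and $\|\p_t\rho_v+\p_xj_v\|_{L^1_{t,x}}\lesssim N(v)^2$. Moreover
\[
|j_v-2g(u_0)\xi_\omega\rho_v|\le C\delta_0\lambda\rho_v+C(\delta_0)\|v(t)\|_{L^2}^2,
\]
with $C$ independent of $\delta_0$. For $\lambda=1$ this is trivial. For $\lambda\ge2$, apply the weighted Bernstein inequality to $e^{-ix\xi_\omega}v$, and use $h(y)=g(u_0(x))+O(\delta_0)$ for $|x-y|\le\delta_0$. The rest of the convolution is bounded by the last term.

The same bounds hold for a transversal wave $z$ of type $\omega'\in\Omega_\mu$. Up to terms whose time integral is $O(N(v)^2N(z)^2)$,
\[
\frac d{dt}\iint_{y<\Psi(t,x)}\rho_v(y)\rho_z(x)\,dx\,dy=\int\rho_z\,(\rho_v\circ\Psi)\Big(2g(u_0)(\xi_{\omega'}-\xi_\omega)+O(\delta_0\max(\lambda,\mu)+1)\Big)dx.
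\]
If $\delta_0$ is small and $\max(\lambda,\mu)$ is large, the last factor has a fixed sign and size $\max(\lambda,\mu)$. Integrating in time gives \eqref{T2}.
\end{proof}

By \eqref{sharp}, these bounds pass to $v^\sharp_\omega$ with $n_\lambda(v;I)$ in place of $N$. They may also be summed over the cubes of $\cQ_\lambda$.

\subsection{The paradifferential source term}
Let $f_{\omega,Q}=(i\p_t+A_{h_\lambda})v_{\omega,Q}$. Writing a commutator as an integral gives, for any matrix $k$,
\begin{equation}\label{com}
|P_\omega A_k\tilde v_\lambda-A_kv_\omega|\lesssim\lambda\,M_\lambda(\nabla k)\,\tilde v^\sharp_\lambda.
\end{equation}
Similarly $\p_tu_{\le\ell}=ig^{jk}(u)\p_j\p_ku_{\le\ell}+O(1)$, because $U$ is bounded. Together with \eqref{para}, these facts yield
\begin{equation}\label{pt}
[h_\lambda]\lesssim W_\lambda+\lambda^{-1}\lesssim1,\qquad|f_{\omega,Q}|\lesssim\tc_Q\big((1+\lambda W_\lambda)\tilde v_\lambda^\sharp+|e_\omega|\big).
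\end{equation}

\begin{prop}\label{p:e}
Assume \eqref{close} and let $\omega\in\Omega_\lambda$.

a) If $\|v_\mu(t)\|_{l^1_\mu}\le c_\mu$ for all $\mu$, then $\|e_\omega(t)\|_{l^1_\lambda}\lesssim\lambda c_\lambda$.

b) Assume \eqref{H}, and that $n_\mu(v;J)\le c_\mu$ for all $\mu$ and all $\mu$-admissible $J$. Then on each $\lambda$-admissible interval $I$,
\[
\sum_{Q\in\cQ_\lambda}\|\tc_Qe_\omega\|_{Y_\omega}\lesssim_B\lambda^{-\delta/2}c_\lambda.
\]
\end{prop}

\begin{proof}
For a smooth function $H$, and $Z=Z^{\mu,\tau}$, we have
\begin{equation}\label{tel}
H(Z)-H(Z_{\le\nu_0})=\sum_{\nu>\nu_0}G_\nu Z_\nu,\qquad G_\nu=\int_0^1H'(Z_{\le\nu/2}+\tau'Z_\nu)\,d\tau',
\end{equation}
with $|\nabla^kG_\nu|\lesssim\nu^k$. Let $\Pi_\varrho$ be a smooth multiplier supported where $|\xi|\approx\varrho$. Taking $\nu_0=1/2$ we get, for any $K$,
\begin{equation}\label{mey}
|\Pi_\varrho H(Z)|\lesssim\sum_\nu\min(1,\nu/\varrho)^K\,\varphi_\varrho*(\nu u^\sharp_\nu).
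\end{equation}
In this proof $u^\sharp$ stands for $u^\sharp+\tilde u^\sharp$. In case (A) the sum only contains $\nu\le2\mu$. In particular $\|\Pi_\varrho H(Z)\|_{L^\infty L^2}\lesssim\varrho^{-r}$.

Each term of $e_\omega$ is an average of expressions $\max(\lambda,\mu)P(Hv')$. Here $P$ has the support and bounds of $P_\omega$, and $v'$ is $v_\mu$, $\mu^{-1}\nabla v_\mu$ or a conjugate. The coefficient is $H(Z)$ if $\mu\not\sim\lambda$, and $H(Z)-H(Z_{\le\ell})$ if $\mu\sim\lambda$ and $\lambda\ge64\ell_0$. The second order term carries the larger factor $\lambda\mu$. This is compensated in all the estimates below, since the expansion of $g(z)$ contains $z_\nu$ instead of $Z_\nu$ and so gains $\nu^{-1}$.

For $\lambda<64\ell_0$, the terms with $\mu\sim\lambda$ trivially satisfy (a), and (b) follows from (a). So (b) is needed only for $\lambda\ge64\ell_0$.

For (b), let $w_Q$ be test functions. Since $\tc_Qw_Q$ varies slowly at scale $\lambda^{-1}$, we may drop $P$. Subadditivity gives, for all $\nu$,
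\[
n_\nu(u;I)\lesssim B\nu^{-s_0}\max(1,\nu/\lambda).
\]
If $\omega'\in\Omega_\mu$ is transversal to $\omega$, then \eqref{sharp}, \eqref{T2} and the Cauchy--Schwarz inequality give
\begin{equation}\label{tri}
\sum_Q\iint\tc_Q|H|v^\sharp_{\omega'}w_Q\lesssim\frac{\min(\lambda,\mu)^{\frac{d-1}2}}{\max(\lambda,\mu)^{\frac12}}\,n_\mu(v;I)\sup_{Q'\in\cQ_\mu}\sum_Q\|\tc_Q\tc_{Q'}H\|_{L^2}.
\end{equation}
The supremum is $\lesssim\sup_{Q'}\|H\|_{L^2(I\times Q')}$ if $\mu\lesssim\lambda$, and $\lesssim(\mu/\lambda)^{d/2}\|H\|_{L^2}$ if $\mu\ge\lambda$.

\medskip
{\bf Case 1, $\mu\le\lambda/16$.} We may replace $H$ by $\Pi_\lambda H$. In case (B), Bernstein's inequality bounds the contribution to (a) by $\lambda^{1-r}\mu^{d/2}c_\mu$. By \eqref{mey} and the local energy bound,
\[
\|\Pi_\lambda H\|_{L^2(I\times Q')}\lesssim B(\mu/\lambda)^{1/2}\lambda^{-r},\qquad Q'\in\cQ_\mu.
\]
Thus \eqref{tri} bounds the contribution to (b) by $B\lambda^{-r}\mu^{d/2}c_\mu$. Since $\mu^{d/2}c_\mu=1$, summing in $\mu$ costs only $\log\lambda$.

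In case (A), the restriction $\nu\le2\mu$ in \eqref{mey} multiplies both bounds by an arbitrarily high power of $\mu/\lambda$. The sums are then $O(\lambda^{1-\delta}c_\lambda)$ and $O(B\lambda^{-\delta}c_\lambda)$.

\medskip
{\bf Case 2, $\mu\ge16\lambda$.} We may replace $H$ by $\Pi_\mu H$. Since $\|Pf\|_{l^1_\lambda}\lesssim\lambda^{d/2}\|f\|_{L^1}$, the contribution to (a) is $\lesssim\lambda^{d/2}\mu^{1-r}c_\mu$. These terms sum to $O(\lambda^{1-\delta}c_\lambda)$.

By \eqref{tri}, the contribution to (b) is $\lesssim\mu^{-\delta}(\mu/\lambda)^{1/2}n_\mu(v;I)$. In case (A) we have $n_\mu(v;I)\lesssim(\mu/\lambda)c_\mu$ and $\sigma>3/2$. In case (B) we have $n_\mu(v;I)\le\mu^{-d/2}$. Either way the sum is $O(\lambda^{-\delta}c_\lambda)$.

\medskip
{\bf Case 3, $\mu\sim\lambda$.} Part (a) follows from the $L^\infty$ bound for the coefficient. For (b), use \eqref{tel} with $\nu_0=\ell$. Decompose $Z_\nu$ and $v_\mu$ into pieces of types $\omega_1$ and $\omega_2$; either piece may be conjugated.

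If $\omega_1$ is transversal to $\omega$, the contribution is at most a constant times
\[
\lambda\sum_Q\|\nu u^\sharp_{\omega_1}w_Q\|_{L^2}\|\tc_Qv^\sharp_\mu\|_{L^2}\lesssim B\lambda^{\frac{d-1}2}\nu^{\frac12-r}c_\lambda.
\]
This sums over $\nu>\ell$ to $O(B\lambda^{-\delta}c_\lambda)$, since $r>1/2$. Otherwise $\nu\approx\lambda$. If $\omega_2$ is transversal to $\omega$, then \eqref{tri} with $H=\nu u_\nu^\sharp$ gives the same bound.

In the remaining case $\xi_{\omega_1}$ and $\xi_{\omega_2}$ are within $\lambda/25$ of $\xi_\omega$. Then $|\xi_\omega\pm\xi_{\omega_1}\pm\xi_{\omega_2}|\ge\lambda/3$ for all signs, so we may replace $G_\nu$ by $\Pi_\lambda G_\nu$. Applying \eqref{mey} to $H'$ gives
\[
\|\Pi_\lambda G_\nu\|_{L^4}\lesssim B\lambda^{\frac{d-1}4+\delta_1-r}.
\]
Placing all four factors in $L^4$, we obtain $B^2\lambda^{d+4\delta_1-2r}c_\lambda\le B^2\lambda^{-\delta}c_\lambda$.
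\end{proof}

We record two consequences. By \eqref{para} and part (a), every solution satisfying \eqref{close} obeys
\begin{equation}\label{dt}
\|\p_tu_\lambda\|_{l^1_\lambda}\lesssim\lambda^{2-s_0}.
\end{equation}
Next let $I=[t_0,t_1]$ with $|I|\le\lambda^{-1}$. The $L^2$ energy identity and Bernstein's inequality give $N(v_{\omega,Q})\lesssim\|v_{\omega,Q}(t_0)\|_{L^2}+\|f_{\omega,Q}\|_{L^1L^2}$. Hence
\begin{equation}\label{short}
n_\lambda(v;I)\lesssim\|v_\lambda(t_0)\|_{l^1_\lambda}+\lambda|I|\,c_\lambda\sup_{t\in I,\,\mu}c_\mu^{-1}\|v_\mu(t)\|_{l^1_\mu}.
\end{equation}

\section{Nontrapping metrics}\label{s:trap}

\begin{prop}\label{p:esc}
Let $u_0\in l^1H^{s_0}$, and assume that no bicharacteristic of $g(u_0)$ with $\xi\neq0$ stays in a bounded set for all $t\ge0$. There are $\eta_1>0$, a continuous function $\varpi(x)>0$ and constants $C_\alpha$ with the following property. If $\|\phi-u_0\|_{l^1H^{s_0}}\le\eta_1$ and $a=g^{jk}(\phi)\xi_j\xi_k$, there is a real $C^1$ function $q(x,\xi)$, homogeneous of degree zero in $\xi$, such that
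\begin{equation}\label{esc}
H_aq\ge(|\Phi|+\varpi)|\xi|,\qquad|\p_\xi^\alpha q|+|\p_\xi^\alpha\nabla_xq|\le C_\alpha|\xi|^{-|\alpha|}.
\end{equation}
In particular $\phi$ is nontrapping. If $\phi\in C_c^\infty$, then $q$ is a symbol in $S^0$ for $|\xi|\ge1/4$.
\end{prop}

\begin{proof}
Put $\vartheta=\xi/|\xi|$. On functions of $(x,\vartheta)$, the operator $|\xi|^{-1}H_a$ acts as a continuous vector field
\[
V=2\vartheta\cdot\nabla_x+O(|\Phi|)\nabla_{x,\vartheta}.
\]
Its integral curves are the reparametrized projections of bicharacteristics.

\emph{The exterior region.} Bernstein's inequality in $d-1$ variables, followed by the Cauchy--Schwarz inequality on each cube, gives
\[
\|f\|_{L^\infty}+\sum_j\int\sup_{x_j=y}|f(x)|\,dy\lesssim\|f\|_{l^1H^r}.
\]
Also $C_c^\infty$ is dense in $l^1H^r$. Given a small $\ve_0$, we can therefore choose $R\ge1$ and $\eta_1$ so that each $\phi$ admits continuous functions $f_j\ge0$ with
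\[
f_j(x_j)\ge|\Phi(x)|\ \text{ for }|x|\ge R,\qquad\|f_j\|_{L^1\cap L^\infty}\le\ve_0.
\]
If $\phi\in C_c^\infty$ we take $f_j\in C_c^\infty$. Define
\[
p_0=\frac{y\cdot\vartheta}{(R^2+|y|^2)^{1/2}},\quad y=x+8R\vartheta,\qquad p_1=\sum_j\vartheta_j\int_{-\infty}^{x_j}f_j.
\]
The shift in $p_0$ is borrowed from \cite{MMT3}. With $C$ independent of $R$, we have
\[
Vp_0\ge\varpi-C|\Phi|,\qquad Vp_1\ge2\sum_jf_j\vartheta_j^2-C\ve_0|\Phi|,
\]
where $\varpi=\min_\vartheta2R^2(R^2+|y|^2)^{-3/2}$. For small $\ve_0$, the function $p=p_0+(C+1)p_1$ satisfies $|p-p_0|\le1/100$ and
\[
Vp\ge|\Phi|+\varpi\quad\text{for }|x|\ge R.
\]
For $|x|\le R$ we have $|Vp|\lesssim1$ and $p_0\ge7/\sqrt{51}$.

Let $\psi$ be a smooth nondecreasing function of $p$, equal to $0$ for $p\le0.8$ and to $1$ for $p\ge0.9$. Then $\psi=1$ for $|x|\le R$, and $V\psi\ge0$ everywhere. On the part of its support where $|x|\ge100R$ we have $x\cdot\vartheta\ge|x|/2$, and hence $V|x|>0$.

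\emph{The compact region.} Let $V_0$ be the field for $\phi=u_0$. Extend it by homogeneity, tangent to the spheres, to
\[
\mathcal K=\{|x|\le300R,\ 1/2\le|\vartheta|\le2\}.
\]
There are $L,\alpha>0$ such that $\int_0^L|\dot\gamma-V_0(\gamma)|\ge\alpha$ for every Lipschitz curve $\gamma:[0,L]\to\mathcal K$. Otherwise the Arzel\`a--Ascoli theorem would give an integral curve that stays in $\mathcal K$ for all $t\ge0$. For $P\in\mathcal K$ put
\[
\tilde q(P)=\sup\Big\{\tau-\frac L\alpha\int_0^\tau|\dot\gamma-V_0(\gamma)|\ :\ \tau\ge0,\ \gamma:[0,\tau]\to\mathcal K\text{ Lipschitz},\ \gamma(\tau)=P\Big\}.
\]
Then $0\le\tilde q\le L$. Appending a rapidly traversed segment to $\gamma$ shows that $\tilde q$ is locally Lipschitz in the interior. Appending the segment $P+tV_0(P)$ shows that $V_0\tilde q\ge1$ almost everywhere.

Since $V_0$ is continuous, a fixed mollification $q_1$ of $\tilde q$ satisfies $0\le q_1\le L$ and $V_0q_1\ge3/4$ for $|x|\le200R$, $|\vartheta|=1$. After decreasing $\eta_1$, we have $Vq_1\ge1/2$ there for every $\phi$.

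\emph{Gluing.} Let $\chi_1(|x|)$ be a smooth nonincreasing cutoff, equal to $1$ for $|x|\le100R$ and supported in $|x|<200R$. The function $q_2=\psi\,(L-\chi_1(L-q_1))$ satisfies
\[
Vq_2=(L-\chi_1(L-q_1))V\psi+\psi\chi_1Vq_1-\psi(L-q_1)V\chi_1\ge\psi\chi_1/2.
\]
Thus $q=p+C'q_2$ satisfies \eqref{esc} for large $C'$.

Along a bicharacteristic $a$ is constant, so $|\xi|$ is bounded above and below. By \eqref{esc}, the total time spent in any ball is finite. As the speed is bounded, $|x(t)|\to\infty$ at both ends.
\end{proof}

\section{The Linear Flow}\label{s:lin}

In either case (A) or (B), define
\[
\fn=\fn_\kappa=\sup_\lambda\ \sup_{I\ \lambda\text{-admissible}}\frac{n_\lambda(v;I)}{c_\lambda},\qquad\fd=\sup_{\lambda,t}\frac{\|v_\lambda(t)\|_{l^1_\lambda}}{c_\lambda}.
\]
In $\fd$ the time ranges over $[0,T]$ if $\kappa<\infty$. If $\kappa=\infty$ we take only $t=0$, and we need only consider $I=[0,T]$.

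\begin{prop}\label{p:lin}
There is a constant $C_1$, independent of $B$, with the following property. For each $B$ there are $\eta,T_0>0$, independent of $\kappa$ and of the sequence $c_\lambda$, such that \eqref{close}, \eqref{H}, $T\le T_0$ and $\fn<\infty$ imply $\fn\le C_1\fd$.
\end{prop}

The proof occupies this section. We first fix a small $\ve$, independent of $B$. We then choose, in this order, a frequency $\Lambda$, a function $\phi$, a frequency $\Lambda_1$, and finally $\eta\le\eta_1$ and $T_0$. Constants that depend on $B,\Lambda,\phi$ are denoted by $C_*$; the implicit constants do not depend on them. We write $o(1)$ for a quantity at most $C_*(\lambda^{-1}+T)^\alpha$, with a fixed $\alpha>0$. Note that $\|v_\mu(t)\|_{l^1_\mu}\lesssim\fn c_\mu$ for all $t$.

\subsection{A smooth reference function}

\begin{lemma}\label{l:W}
We can choose $\phi\in C_c^\infty$ with $\|\phi-u_0\|_{l^1H^{s_0}}\le\eta_1$ so that, for small $\eta$ and $T_0$, the weight
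\[
W'_\lambda=M_\lambda(U_{\le\ell}-\Phi)+M_\lambda(\tilde U_{\le\ell}-\Phi)
\]
satisfies
\[
\lambda\iint W'_\lambda w^2\le\ve,\qquad\lambda\iint W_\lambda w^2\le C_*.
\]
Here $w$ is any test function of frequency $\mu\sim\lambda$ on an interval $I$ with $|I|\le8\kappa/\lambda$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge\ell_0$. For $\lambda<64\Lambda$ both integrals are $O(\Lambda T)$. Otherwise
\[
M_\lambda(U_{\le\ell}-\Phi)\lesssim M_\lambda(U_{\le\Lambda}-\Phi)+\sum_{\Lambda<\nu\le\lambda/64}\nu u^\sharp_\nu.
\]
By \eqref{T1}, \eqref{T2} and \eqref{H},
\[
\lambda\iint\nu u_\nu^\sharp w^2\le\lambda\sum_{Q\in\cQ_\nu}\|\nu u_\nu^\sharp w\|_{L^2(I\times Q)}\|w\|_{L^2(I\times Q)}\lesssim B\nu^{-\delta}.
\]
Choose $\Lambda$ so that $B\Lambda^{-\delta}\ll\ve$ and $\|u_0-S_{\le\Lambda}u_0\|_{l^1H^{s_0}}\le\eta_1/2$.

By \eqref{T1} on unit cubes, the remaining term contributes at most a constant times
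\[
\sum_{Q\in\cQ_1}\|U_{\le\Lambda}-\Phi\|_{L^\infty(I\times Q)}.
\]
Let $\phi$ be $S_{\le\Lambda}u_0$ multiplied by a cutoff to a large ball. By \eqref{close}, \eqref{dt} and Bernstein's inequality, this sum is $\ll\ve$ when the ball is large and $\eta,T_0$ are small. The same argument applies to $\tilde U$. Finally $W_\lambda\le W_\lambda'+2M_\lambda\Phi$, and $\Phi$ is again handled on unit cubes.
\end{proof}

\subsection{The estimate in the compact region}
Let $q$ be the escape function for $\phi$. Choose a real $\zeta\in C_c^\infty$ with $|\Phi|\le\zeta^2\le|\Phi|+\varpi$.

\begin{lemma}\label{l:doi}
If $\omega\in\Omega_\lambda$ and $I=[t_0,t_1]$ is $\lambda$-admissible, then
\[
\lambda\|\zeta v_\omega\|_{L^2(I\times\R^d)}^2\lesssim\big(\fd^2+(\ve+o(1))\fn^2\big)c_\lambda^2.
\]
\end{lemma}

\begin{proof}
Modulo terms of order zero,
\[
\cL(\phi)v=A_{g(\phi)}v+b\cdot\nabla v+\tilde b\cdot\nabla\bar v,
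\]
with complex matrices $b,\tilde b\in C_c^\infty$ of size $O(|\Phi|)$. Put $k_\nu=h_\nu-g(\phi)$, so that $M_\nu k_\nu+M_\nu\nabla k_\nu\lesssim W'_\nu$. From \eqref{para} and \eqref{com}, for $\omega\in\Omega_\nu$,
\begin{equation}\label{split}
\p_tv_\omega=iP_\omega\cL(\phi)v+iA_{k_\nu}v_\omega-ie_\omega+O(\nu W'_\nu\tilde v^\sharp_\nu)+\mathcal E_\omega.
\end{equation}
The term $\mathcal E_\omega=-iP_\omega\cL(\phi)(v-\tilde v_\nu)$ satisfies $\|\mathcal E_\omega\|_{L^2}\le C_*\fn c_\nu$, because $\phi$ is smooth.

Let $\theta_\nu=\min(\nu/\lambda,\lambda/\nu)^{\sigma_*+3}$. Then
\begin{equation}\label{sum}
\sum_\nu\theta_\nu^2\max(1,\nu/\lambda)\,\nu^{-\alpha}c_\nu^2\lesssim\lambda^{-\alpha}c_\lambda^2,\qquad0\le\alpha\le1.
\end{equation}
Define an even symbol $\theta>0$ by $\theta(\xi)^2=\sum_\nu\theta_\nu^2\sum_{\omega\in\Omega_\nu}p_\omega(\xi)^2$. It satisfies $|\p^\alpha\theta|\lesssim\theta\la\xi\ra^{-|\alpha|}$ uniformly in $\lambda$.

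Let $s_\nu\ge0$ be a smooth cutoff to $\nu/8\le|\xi|\le8\nu$, equal to $1$ for $\nu/4\le|\xi|\le4\nu$. For a large $K$, define the Weyl operators
\[
\mathbf Q_\nu=\mathrm{Op}^w(s_\nu e^{-Kq}),\qquad\mathbf R_\nu=\mathrm{Op}^w\big(-is_\nu e^{-Kq}\,\tilde b\cdot\xi/a\big),\qquad\nu\ge2,
\]
and put $\mathbf Q_1=1$, $\mathbf R_1=0$. Our energy is
\[
E(t)=\sum_\nu\theta_\nu^2\sum_{\omega\in\Omega_\nu}\Big(\la\mathbf Q_\nu v_\omega,v_\omega\ra+\Re\la\mathbf R_\nu P_\omega\bar v,v_\omega\ra\Big).
\]
By \eqref{esc}, for $\nu\ge2$ the kernels of $\mathbf Q_\nu$, $[\nabla,\mathbf Q_\nu]$ and $\nu\mathbf R_\nu$ are $O(\nu^d\la\nu(x-y)\ra^{-n})$ for every $n$, \emph{uniformly in $\phi$}. In particular $E(t_0)\lesssim\fd^2c_\lambda^2$.

We use the sharp G\aa rding inequality for systems \cite[Theorem 18.6.14]{Hor}: a nonnegative Hermitian symbol $p\in S^k$ satisfies $\la\mathrm{Op}^w(p)f,f\ra\ge-C\|f\|^2_{H^{(k-1)/2}}$. With $k=0$ and \eqref{sum} it gives $E(t_1)\ge-C_*\lambda^{-1}\fn^2c_\lambda^2$. We now insert \eqref{split} into $dE/dt$.

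\emph{The smooth part.} The term $\tilde b\cdot\nabla\bar v$ produces a form pairing $\bar v$ with $v$, with principal symbol $-2\theta^2e^{-Kq}\tilde b\cdot\xi$. The action of $A_{g(\phi)}$ on the correction produces the opposite symbol, so the two cancel. Up to $O(C_*\|\theta(D)v\|_{L^2}^2)$, what remains is $\la\mathcal G\theta(D)v,\theta(D)v\ra$. For large $|\xi|$, the operator $\mathcal G\in OPS^1$ has the Hermitian symbol
\[
e^{-Kq}\big(-KH_aq+\theta^{-2}H_a\theta^2-b\cdot\xi-(b\cdot\xi)^*\big)\le e^{-Kq}\big(-K\zeta^2+C|\Phi|\big)|\xi|.
\]
Fix $K=C+1$, which does not depend on $\phi$. By G\aa rding's inequality, and after commuting $\zeta$ with Fourier multipliers, the smooth part of $dE/dt$ is at most
\[
-c\lambda\sum_{\omega\in\Omega_\lambda}\|\zeta v_\omega\|_{L^2}^2+C_*\fn^2c_\lambda^2.
\]

\emph{The rough part.} Since $\mathbf Q_\nu$ is self-adjoint and $k_\nu$ is real and symmetric,
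\[
2\Re\la iA_{k_\nu}v_\omega,\mathbf Q_\nu v_\omega\ra=2\Im\la k_\nu^{jl}\p_lv_\omega,[\p_j,\mathbf Q_\nu]v_\omega\ra-i\la[\mathbf Q_\nu,k_\nu^{jl}]\p_lv_\omega,\p_jv_\omega\ra.
\]
By the kernel bounds, this is $O(\nu\int W'_\nu(\tilde v_\nu^\sharp)^2)$. The same bound holds for the pairing of $A_{k_\nu}v_\omega$ with the correction, and for the fourth term in \eqref{split}.

Divide $I$ into $O(\max(1,\nu/\lambda))$ intervals that are $\nu$-admissible. By Proposition \ref{p:bil}(a) and Lemma \ref{l:W}, the time integral of these terms is $O(\ve\max(1,\nu/\lambda)\fn^2c_\nu^2)$. On the same subintervals, \eqref{sharp} and Proposition \ref{p:e}(b) give
\[
\iint|e_\omega||\mathbf Q_\nu v_\omega|\le C_*\max(1,\nu/\lambda)\,\nu^{-\delta/2}\fn^2c_\nu^2.
\]
The pairing of $e_\omega$ with the correction contributes $O(T\fn^2c_\nu^2)$, by Proposition \ref{p:e}(a). The term $\mathcal E_\omega$ contributes $O(C_*T\fn^2c_\nu^2)$. Summing by \eqref{sum} and integrating over $I$ proves the lemma.
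\end{proof}

\subsection{The $L^4$ bound in one dimension}
When $d=1$ the proof of Proposition \ref{p:bil}(b) loses a power of $\lambda$. We avoid the loss by comparing a wave with its translates along geodesics.

\begin{lemma}\label{l:1d}
Let $d=1$, $\lambda\ge64\ell_0$ and $\omega\in\Omega_\lambda$. On a $\lambda$-admissible interval,
\[
\|v_{\omega,Q}\|_{L^4}\le C_*\big(N(v_{\omega,Q})+\|f_{\omega,Q}\|_{Y_\omega}\big).
\]
\end{lemma}

\begin{proof}
Write $h=h_\lambda$, $W=W_\lambda$ and $N=N(v_{\omega,Q})$. We use the coordinate $y=\int_0^xh^{-1/2}dx'$ and put $\beta=\p_ty$. A superscript $\alpha$ denotes translation by $\alpha$ in $y$. Each component $\psi$ of $v_{\omega,Q}$ solves
\[
i(\p_t+\beta\p_y)\psi+\p_y^2\psi=f,\qquad|f|\lesssim|f_{\omega,Q}|+\lambda Wv_{\omega,Q}^*.
\]
We have $|\beta_y|\lesssim1+\lambda W$ by \eqref{pt}. We claim that, for $|\alpha|\le1$,
\begin{equation}\label{beta}
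|\beta^\alpha-\beta|\lesssim W+W^\alpha+\Big|\int_0^\alpha W^{\alpha'}d\alpha'\Big|+\lambda^{-1}.
\end{equation}
Indeed, $\beta^\alpha-\beta$ is the integral of $\p_t(h^{-1/2})$ over an interval in $x$. This integrand is a linear combination of $\p_tu_{\le\ell}$ and $\p_t\tilde u_{\le\ell}$, whose coefficients are smooth functions of $u_{\le\ell}$ and $\tilde u_{\le\ell}$. Substitute
\[
\p_tu_{\le\ell}=i\p_xS_{\le\ell}(gu_x)-iS_{\le\ell}F
\]
and integrate the first term by parts. Then \eqref{beta} follows from the bounds
\[
|S_{\le\ell}(gu_x)|\lesssim W+\lambda^{-1},\qquad|F(U)|\lesssim|U_{\le\ell}|+|U-U_{\le\ell}|^2,\qquad\|U-U_{\le\ell}\|_{L^2_x}^2\lesssim\lambda^{-1}.
\]
Consequently, for $|\alpha|\le2\alpha_0$ with $\alpha_0$ small, translation by $\alpha$ is a map $\Psi$ as in Proposition \ref{p:bil}(c). Thus $(v_{\omega,Q}^*)^\alpha/(CN)$ is a test function.

Let $|\alpha|\le\alpha_0$, and put $\mathsf n=\bar\psi\psi^\alpha$ and $\mathsf j=i(\bar\psi\psi_y^\alpha-\bar\psi_y\psi^\alpha)$. Then
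\[
\p_t\mathsf n+\p_y(\beta\mathsf n-\mathsf j)=\beta_y\mathsf n+i\bar f\psi^\alpha-i\bar\psi f^\alpha+(\beta-\beta^\alpha)\bar\psi\psi^\alpha_y.
\]
By \eqref{beta}, Lemma \ref{l:W} and the Cauchy--Schwarz inequality, the right side has $L^1_{t,y}$ norm at most $C_*N(N+\|f_{\omega,Q}\|_{Y_\omega})$. Put $\rho=|\psi|^2$. Up to the contribution of that right side,
\[
\frac d{dt}\iint_{y<y'}\mathsf n(y)\bar{\mathsf n}(y')\,dy\,dy'=\int(\mathsf j\bar{\mathsf n}-\mathsf n\bar{\mathsf j})\,dy=2i\int\rho\,\p_y\rho^\alpha\,dy.
\]
Hence $\mathcal K(\alpha)=\iint\rho\rho^\alpha\,dy\,dt$ satisfies
\[
|\mathcal K'(\alpha)|\le C_*N^3(N+\|f_{\omega,Q}\|_{Y_\omega}),\qquad|\alpha|\le\alpha_0.
\]
Since $\mathcal K\ge0$ and $\int\mathcal K\,d\alpha\lesssim N^4$, the same bound holds for $\mathcal K(0)\approx\|\psi\|_{L^4}^4$.
\end{proof}

\subsection{Proof of Proposition \ref{p:lin}}
Let $\lambda\ge\Lambda_1$, where $\Lambda_1$ exceeds $64\ell_0$ and the diameter of the support of $\zeta$. Let $I=[t_0,t_1]$ be $\lambda$-admissible, and put $\|f\|_W^2=\iint(1+\lambda W_\lambda)f^2$. The $L^2$ energy identity, \eqref{pt} and Proposition \ref{p:bil}(a) give
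\[
N_0(v_{\omega,Q})^2\lesssim\|v_{\omega,Q}(t_0)\|_{L^2}^2+\|v^*_{\omega,Q}\|_W^2+\|\tc_Q\tilde v^\sharp_\lambda\|_W^2+\|\tc_Qe_\omega\|_{Y_\omega}N(v_{\omega,Q}).
\]
Take square roots and sum, using \eqref{sharp} and Proposition \ref{p:e}(b). This yields
\[
\sum_{\omega,Q}N_0(v_{\omega,Q})\lesssim\fd c_\lambda+o(1)\fn c_\lambda+\sum_{\mu\sim\lambda}\ \sum_{\omega'\in\Omega_\mu,\,Q'\in\cQ_\mu}\|v^*_{\omega',Q'}\|_W.
\]
We have $W_\lambda\le W'_\lambda+2M_\lambda\Phi$ and $\varphi_\lambda*M_\lambda\Phi\lesssim\zeta^2+C_*\lambda^{-1}$. By Lemma \ref{l:W},
\[
\|v^*_{\omega',Q'}\|_W\lesssim\lambda^{1/2}\|\zeta v_{\omega',Q'}\|_{L^2}+(\ve^{1/2}+o(1))N(v_{\omega',Q'}).
\]
By the choice of $\Lambda_1$, we also have $\sum_{Q'}\|\zeta v_{\omega',Q'}\|_{L^2}\lesssim\|\zeta v_{\omega'}\|_{L^2}$. Lemma \ref{l:doi}, applied on at most eight subintervals, now gives
\[
\sum_{\omega,Q}N_0(v_{\omega,Q})\lesssim\big(\fd+(\ve^{1/2}+o(1))\fn\big)c_\lambda.
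\]

If $d\ge2$, then $N\lesssim N_0$ by Proposition \ref{p:bil}(b). If $d=1$, then \eqref{pt}, Lemma \ref{l:W} and Proposition \ref{p:e}(b) give $\sum_Q\|f_{\omega,Q}\|_{Y_\omega}\le C_*\fn c_\lambda$. By Lemma \ref{l:1d}, the $L^4$ part of $n_\lambda$ is then at most $C_*\lambda^{-\delta_1}\fn c_\lambda$.

Choose $\Lambda_1$ large and $T_0$ small, so that the terms $o(1)$ are below $\ve^{1/2}$. We obtain
\[
n_\lambda(v;I)\lesssim(\fd+\ve^{1/2}\fn)c_\lambda
\]
for $\lambda\ge\Lambda_1$. For $\lambda<\Lambda_1$ this follows from \eqref{short}, provided $\Lambda_1T_0\le\ve$. Taking the supremum gives $\fn\le C(\fd+\ve^{1/2}\fn)$, with $C$ independent of $B$ and $\ve$. We fix $\ve$ so that $C\ve^{1/2}\le1/2$. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Proof of Proposition \ref{p:main}}
By \eqref{short}, after increasing $C_1$, we have $\fn_1\le C_1\fd$ in case (A). Subadditivity gives $\fn_{2\kappa}\le2\fn_\kappa$.

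First take $c_\lambda=\lambda^{-s_0}$. Then $\fd\le M:=\|u_0\|_{l^1H^{s_0}}+1$. Apply Proposition \ref{p:lin} with $B=2C_1M$. If $\fn_\kappa\le C_1M$, then \eqref{H} holds with $2\kappa$, and hence $\fn_{2\kappa}\le C_1M$. By induction, \eqref{H} holds with $\kappa=\infty$, for $u$ and likewise for $\tilde u$.

For (a), we may add a constant to $\gamma$ and let it tend to zero at the end. Then $\fd$ is finite when the supremum is taken over all times, and so $\fn_\kappa$ is finite for finite $\kappa$. Proposition \ref{p:lin} bounds $\fn_\kappa$ uniformly in $\kappa$, so $\fn_\infty<\infty$. The same proposition with $\kappa=\infty$ now gives $\fn_\infty\le C_1$, which implies (a).

For (b) we only have to check that $\fn_\infty<\infty$ in case (B). From the definition of $N$,
\[
N(v_{\omega,Q})\lesssim\lambda\|v_{\omega,Q}\|_{L^\infty L^2}+\lambda^{-1}\|f_{\omega,Q}\|_{L^1L^2}.
\]
By \eqref{H} and \eqref{dt}, the sum over $\omega$ and $Q$ is $O(B\lambda^{1-s_0})$, which suffices. \qed

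\subsection{Uniqueness}
Let $s>\frac d2+1$, and choose $s_0<s$ and $\sigma_*\ge s+3$. Suppose that two solutions in $C([0,T];l^1H^s)$ agree at a time $t_1$ at which they are nontrapping. Then \eqref{close} holds for a short time afterwards, with $u(t_1)$ in place of $u_0$. By Proposition \ref{p:main}(b) the solutions continue to agree. Hence a solution that remains nontrapping is the only solution with its datum.

\subsection{Regular solutions on a uniform time interval}
Let $\mathcal O$ be a bounded open neighborhood of $u_0$ in $l^1H^s$, contained in the $l^1H^{s_0}$ ball of radius $\eta/4$ about $u_0$. To a datum $f$ we associate the envelope
\[
\gamma^\sigma_\lambda(f)=\sup_\mu\min(\mu/\lambda,\lambda/\mu)^{\delta_1}\mu^\sigma\|f_\mu\|_{l^1_\mu}.
\]
The map $f\mapsto\gamma^\sigma(f)$ is Lipschitz from $l^1H^\sigma$ to $l^2$.

Let $f\in\mathcal O\cap l^1H^{\sigma_*}$. It is nontrapping by Proposition \ref{p:esc}, so Theorem \ref{t:MMT} gives a local solution $u$. As long as \eqref{close} holds and $t\le T_0$, Proposition \ref{p:main}(a) gives $\|u(t)\|_{l^1H^s}\lesssim1$. Together with \eqref{dt}, this implies
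\[
\|u(t)-f\|_{l^1H^{s_0}}\lesssim t\mu^3+\mu^{s_0-s}\qquad\text{for every }\mu\ge1.
\]
Fix $T\le T_0$, independent of $f$, so that the left side is at most $\eta/4$ for $t\le T$. Then $u$ stays in the ball of radius $\eta/2$.

Suppose that $u$ is defined on $[0,T')$ with $T'\le T$. By \eqref{dt} and Proposition \ref{p:main}(a) with $\sigma=\sigma_*$, it has a limit in $l^1H^{\sigma_*}$ at $T'$. The limit is nontrapping, so Theorem \ref{t:MMT} continues the solution. Therefore $u$ exists on $[0,T]$.

\subsection{Rough solutions and continuous dependence}
Let $u^n\in C([0,T];l^1H^s)$ be solutions that satisfy \eqref{close} and whose data converge in $l^1H^s$. The envelopes $\gamma^s(u^n(0))$ converge in $l^2$. By Proposition \ref{p:main}(a), the high frequency tails of $u^n$ are small in $C([0,T];l^1H^s)$, uniformly in $n$. By Proposition \ref{p:main}(b), each dyadic piece converges. Hence $u^n$ converges in $C([0,T];l^1H^s)$, and the limit is a solution that satisfies \eqref{close}.

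Applied to the data $S_{\le\mu}f$ with $f\in\mathcal O$, this proves existence. Applied to an arbitrary convergent sequence in $\mathcal O$, it proves continuous dependence. The solutions remain nontrapping by Proposition \ref{p:esc}.

\subsection{Higher regularity, and the equation \eqref{eq1}}
Let $\sigma>s$. Repeat the construction with $\sigma_*\ge\sigma+3$, using also the envelopes $\gamma^\sigma$. It shows that $l^1H^\sigma$ regularity persists for a time that is uniform over an $l^1H^s$ neighborhood of any nontrapping datum. The orbit $u([0,T])$ is compact in $l^1H^s$, so finitely many steps cover $[0,T]$. This proves part (b) of the theorem.

For part (a), Theorem \ref{t:MMT} supplies regular solutions of \eqref{eq1}. We argue exactly as above, applying Propositions \ref{p:main} and \ref{p:esc} to $(u,\nabla u)\in l^1H^{s-1}$. \qed

\section{Proof of Theorem \ref{t:ill}}

We use Mizohata's growth mechanism in triangular systems for $u=(u^1,u^2)$. In each case we construct a real Schwartz datum $u_0^1$ of norm $O(\ve_1)$ in the endpoint space, with $\ve_1$ small. It has an associated function $\beta$ for which
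\[
\mathcal J=\int_\R\beta(x_1,0)\,dx_1
\]
is as large as we please, while $\ve_1$ stays fixed.

\subsection{The examples}
Let $d\ge2$ and write $x=(x_1,x')$. Take real Schwartz functions $\psi_1(x_1)$ and $\psi_2(x')$ such that $\hat\psi_1$ is supported in $[-1,1]$ and $\hat\psi_2$ in $\{1\le|\xi'|\le2\}$. We require that $\int\psi_1=1$, that $\psi_2$ is even in $x_2$, and that $\p_2^2\psi_2(0)=1$. Put
\[
\phi=\ve_1\sum_{j=1}^nj^{-1}2^{-3j}\psi_1(2^{-j}x_1)\psi_2(2^jx'),\qquad f=\p_2\phi,\qquad\beta=\p_2f.
\]
The $j$th term has frequency $\approx2^j$ and $l^1_{2^j}$ norm $O(\ve_1j^{-1}2^{-j(d/2+2)})$. Therefore
\[
\|\phi\|_{l^1H^{d/2+2}}+\|f\|_{l^1H^{d/2+1}}\lesssim\ve_1,\qquad\mathcal J=\ve_1\sum_{j\le n}j^{-1}.
\]
Also $f=0$ on the $x_1$ axis.

For (b), we take $u_0^1=f$ and the system
\begin{equation}\label{exb}
iu^1_t+\Delta u^1=0,\qquad iu^2_t+\Delta u^2=(\Re\p_2u^1)\,\p_1u^2.
\end{equation}

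For (a), we take $u^1_0=\phi$ and $F=0$. The metric equals $I_d$ except for the entries
\[
g^{12}=g^{21}=\varsigma(\Re\p_2u^1),
\]
where $\varsigma$ is smooth, $|\varsigma|\le1/2$, and $\varsigma(y)=y$ near $0$. At time zero, $a=|\xi|^2+2f\xi_1\xi_2$.

This metric is nontrapping. Indeed $\dot\xi=-2\xi_1\xi_2\nabla f$, so either $\xi$ is constant or the signs $\varsigma_1,\varsigma_2$ of $\xi_1,\xi_2$ are constant. In the latter case $\frac d{dt}(\varsigma_1x_1+\varsigma_2x_2)\ge|\xi_1|+|\xi_2|$. If $x(t)$ stayed bounded for $t\ge0$, then $\dot\xi$ would be integrable and $\xi$ would have a limit $\xi_\infty\ne0$. But then $x\cdot\xi_\infty\to\infty$, a contradiction. Proposition \ref{p:esc} now applies.

For (b) with $d=1$, we replace the coefficient $\Re\p_2u^1$ in \eqref{exb} by $\exp((\Re u^1_x)^4)-1$. We take
\[
u^1_0=\ve_1n^{-1/2}\sum_{j=1}^n2^{-j}\psi_3(2^jx),\qquad\beta=\exp((\p_xu^1_0)^4)-1.
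\]
Here $\psi_3$ is a real Schwartz function with $\psi_3'(0)=1$ and with $\hat\psi_3$ supported in $\{1\le|\xi|\le2\}$. Then $\|u_0^1\|_{l^1H^{3/2}}\lesssim\ve_1$, while $\p_xu_0^1\ge\ve_1n^{1/2}/2$ for $|x|\le c2^{-n}$. Thus $\mathcal J\to\infty$ as $n\to\infty$.

\subsection{Growth of the second component}
Fix $n$. In each system $u^1$ evolves on its own, and the equation for $u^2$ is linear. Apply Theorem \ref{t:main} near $(u^1_0,0)$ and rescale $u^2$. We obtain $T>0$ such that a smooth solution exists on $[0,T]$ for every Schwartz datum $u^2_0$.

Choose $\tau_0$ so that $\int_{-\tau_0}^{\tau_0}\beta(x_1,0)\,dx_1\ge\mathcal J-1$. Let the real function $A(\tau,x)$ solve
\[
A_\tau+2\p_1A+2\p_2(fA)=0\quad\text{for (a)},\qquad A_\tau+2\p_1A+\beta A=0\quad\text{for (b)}.
\]
We take $A(0)\in C_c^\infty$ of $L^2$ norm one, supported very near the point $(-\tau_0,0)$. In both cases the $x_1$ axis is a characteristic, and $\frac d{d\tau}\int A^2=-2\int\beta A^2$. Hence $\|A(\tau_0)\|_{L^2}\le2e^{-\mathcal J/2}$.

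For large $\lambda$ put
\[
w=e^{i(\lambda x_1-\lambda^2t)}A(\lambda t,x),\qquad u_0^2=\ve_1\lambda^{-s}w(0).
\]
Then $\|u_0^2\|_{l^1H^s}\lesssim\ve_1$ as $\lambda\to\infty$, with a constant independent of $n$.

Insert $w$ into the adjoint of the equation for $u^2$, on the interval $0\le t\le\tau_0/\lambda$. The terms of order $\lambda^2$ cancel because $g^{11}=1$. The terms of order $\lambda$ cancel by the equation for $A$, since the coefficients change by $O(\lambda^{-1})$ on this interval. The error is the same exponential times a function that is bounded in $C_c^\infty$. It is therefore $O(\lambda^{-s})$ in $H^{-s}$. Integrating $\frac d{dt}\la u^2,w\ra$, we obtain as $\lambda\to\infty$
\[
\ve_1\lambda^{-s}=\la u_0^2,w(0)\ra\le\lambda^{-s}\big(2e^{-\mathcal J/2}+o(1)\big)\sup_{0\le t\le\tau_0/\lambda}\|u^2(t)\|_{H^s}.
\]
Choosing first $\ve_1$ small, then $n$ large, and then $\lambda$ large proves the theorem. \qed

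\end{document}
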